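# Exact Random Channel Coding Theorems and Their Converses

Claude

*Autonomous unpublished manuscript*

**Abstract**—We show that Gallager parity check ensemble and Shannon random code ensemble are optimal to within $o(1)$ nats of the logarithmic code size on discrete input channels whose likelihood ratios have a suitable accumulation point. These include the binary input additive Gaussian channel (BIAGC). The main step is a converse that improves the minimax meta-converse by Euler's constant. For symmetric binary input channels, we determine the constant term in the expansion of the largest code size. We also determine the smallest error probability, up to a factor $1+o(1)$, at every rate strictly between the critical rate and capacity. Channels with finitely many outputs are not settled.

**Index Terms**—Finite block length, fourth order asymptotics, Gallager parity check ensemble, meta-converse, Shannon random code, type.

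## I. Introduction

Let $P_e^*(n,M)$ be the smallest average word error probability of a code with block length $n$ and $M$ codewords. Let $M^*(n,\epsilon)$ be the largest $M$ with $P_e^*(n,M)\le\epsilon$. Yang and Meng [1] proved achievability bounds for Gallager parity check ensemble and for Shannon random code ensemble with a fixed codeword type. On symmetric channels, their bound for the first ensemble attains the first two terms of $\ln M^*(n,\epsilon)$.

For most nonsingular channels, the third term is known to be $\frac12\ln n$ [3], [4]. Beyond it, the upper and lower bounds have stayed apart. They differ by one nat or more at fixed $\epsilon$ [5], and by a constant factor in error probability at fixed rate [6].

To see where the gap comes from, consider a discrete input memoryless channel (DIMC) with finite input alphabet $\mathcal X$ and densities $p(y|x)$. Under maximum likelihood (ML) decoding, a code of size $M$ satisfies
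$$1-P_e=\frac1M\iint e^s\,\mathbf 1\{p(y^n|x^n)\ge e^s\text{ for some codeword }x^n\}\,ds\,dy^n.\tag{1.1}$$
For a distribution $P$ on $\mathcal X^n$ and real $M>0$, put $\lambda(s)=M\,P\{x^n:p(y^n|x^n)\ge e^s\}$ and
$$\epsilon_{\rm mc}(P,M)=1-\frac1M\iint e^s\min\{1,\lambda(s)\}\,ds\,dy^n.\tag{1.2}$$
The union bound gives $P_e^*(n,M)\ge\epsilon_{\rm mc}(n,M):=\min_P\epsilon_{\rm mc}(P,M)$. This is the minimax meta-converse [2], [7], which is also the non-signaling bound [8], [9]. Since (1.2) is convex in $P$, a permutation invariant $P$ attains the minimum. Independent codewords achieve about $1-e^{-\lambda}$ in place of $\min\{1,\lambda\}$, and the question is which function is correct.

In this paper we prove that $1-e^{-\lambda}$ is correct. Permuting the coordinates of a code does not change its error probability. Exchanging pairs of coordinates whose outputs have nearly equal likelihood ratios perturbs all log-likelihoods by an almost Gaussian vector. We show that rare Gaussian half-spaces of total measure $\lambda$ cover at most $1-e^{-\lambda}+o(1)$ of the space, whatever their correlations. Hence no code does appreciably better than a random one.

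Sections II and III state the results for the two ensembles, and Sections IV–VI prove them. Section VII compares them with earlier work, and Section VIII concludes. The covering inequalities are proved in the appendices. Throughout, $\phi$ and $Q$ are the standard normal density and tail, and $\gamma=0.5772\ldots$ is Euler's constant.

## II. Exact Coding Theorems for Gallager Parity Check Ensemble

Consider a binary input memoryless symmetric channel (BIMSC), and let $A=|\ln(p(Y|0)/p(Y|1))|\in[0,\infty]$. Equivalently, the receiver observes $A$, which is independent of the input $X$, together with $X\oplus Z$, where $\Pr\{Z=1\mid A=a\}=1/(1+e^a)$. We assume that
$$\text{the support of }A\text{ has infinitely many points in some bounded interval.}\tag{2.1}$$
The BIAGC satisfies (2.1). No density or moment assumption is needed.

Let $\mathbf H$ be an $(n-k)\times n$ matrix of independent uniform bits. Let $P_e(\mathcal C^{(Gal)}_{n,k})$ be the average ML error probability of its null space, which has at least $2^k$ words.

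For $\rho>-1$, put $\beta=1/(1+\rho)$ and
$$\psi_\beta(a)=\ln(1+e^{-\beta a}),\qquad h_\beta=\psi_\beta-\beta\,\partial_\beta\psi_\beta,\qquad v_\beta=\partial_\beta^2\psi_\beta.$$
These functions are bounded in $a$ and vanish at $a=\infty$. Gallager's function is
$$E_0(\rho)=\rho\ln2-\ln\mathbf E\,e^{(1+\rho)\psi_\beta(A)-\psi_1(A)}.$$
Let $\mathbf E_\rho$ denote expectation after the law of $A$ is tilted by the exponential in this formula, and put $V_\rho=\mathbf E_\rho v_\beta(A)>0$. Differentiation gives
$$E_0'(\rho)=\ln2-\mathbf E_\rho h_\beta(A),\qquad |E_0''(\rho)|=\mathrm{Var}_\rho\,h_\beta(A)+\beta^3V_\rho.\tag{2.2}$$
The capacity is $C=E_0'(0)$ and the critical rate is $E_0'(1)$. Finally, define
$$\ell_n=\frac{e^{-n(E_0(\rho)-\rho E_0'(\rho))}}{(2\pi n)^{(1+\rho)/2}\,(\beta^2V_\rho)^{\rho/2}\sqrt{(1+\rho)|E_0''(\rho)|}}.$$

**Theorem 1.** *Let a BIMSC satisfy (2.1). Let $n\to\infty$ with $R=\frac1n\ln M=E_0'(\rho)$, where $\rho$ may vary with $n$ in a compact subset of $(-1,1)$. Let $P_e$ be either $P_e^*(n,M)$ or, when $M=2^k$, $P_e(\mathcal C^{(Gal)}_{n,k})$. In both cases the following hold.*

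1) *For every fixed real $\alpha$,*
$$P_e=\epsilon_{\rm mc}(n,Me^\alpha)+\Big(\frac{\Gamma(1-\rho)-e^{\rho\alpha}}{\rho}+o(1)\Big)\ell_n,\tag{2.3}$$
*where the fraction means $\gamma-\alpha$ at $\rho=0$.*

2) *If $\rho$ stays bounded away from $0$, then*
$$P_e\sim\frac{\Gamma(1-\rho)}{\rho}\,\ell_n\quad(\rho>0),\qquad 1-P_e\sim\Gamma(-\rho)\,\ell_n\quad(\rho<0).\tag{2.4}$$

**Remark 1.** The fraction in (2.3) changes sign at $\alpha=\rho^{-1}\ln\Gamma(1-\rho)$. So the best code falls short of the meta-converse by this many nats, up to $o(1)$, and Gallager ensemble loses no more. The case $\rho\to0$ covers constant and sub-exponentially decreasing error probabilities, and there the loss is $\gamma$. At a fixed rate strictly between the critical rate and capacity, $P_e^*(n,M)\sim\Gamma(1-\rho)\,\epsilon_{\rm mc}(n,M)$.

**Remark 2.** Under syndrome decoding, all codewords of a linear code have the same error probability. For $M=2^k$, Theorem 1 therefore also holds for maximal error probability. A uniform dither known to the receiver turns any binary input channel into a BIMSC whose capacity is the linear capacity of [1]. So the theorem also applies to dithered codes on asymmetric channels.

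Let $V$ and $T$ be the variance and third central moment of the information density $\imath=\ln2-AZ-\psi_1(A)$. Note that $V_0=\mathbf E\,\mathrm{Var}(\imath\mid A)$.

**Corollary 1.** *Let a BIMSC satisfy (2.1). Fix $\epsilon\in(0,1)$ and put $q=Q^{-1}(\epsilon)$. Then*
$$\ln M^*(n,\epsilon)=nC-\sqrt{nV}\,q+\tfrac12\ln n+K_\epsilon+o(1),\tag{2.5}$$
*where*
$$K_\epsilon=\tfrac12\ln(2\pi eV_0)+\Big(\frac{T}{6V}+\frac{V_0}{2V}\Big)(q^2-1)-\gamma.$$
*Gallager ensemble attains (2.5), apart from the rounding of $k$ to an integer.*

## III. Exact Coding Theorems for Shannon Random Code Ensemble

We now drop symmetry and allow any finite input alphabet. Fix $x_0\in\mathcal X$. For outputs at which all the densities are positive, put
$$g_y=\big(\ln p(y|x)-\ln p(y|x_0)\big)_{x\in\mathcal X}.$$
Let $\mathcal G$ be the support of the law of $g_Y$ on these outputs. With $\|\cdot\|$ the maximum norm, we assume that there are points $g^{(j)}\to g^{(0)}$ of $\mathcal G$, different from $g^{(0)}$, such that
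$$\frac{g^{(j)}-g^{(0)}}{\|g^{(j)}-g^{(0)}\|}\ \text{ converges to a vector with pairwise distinct entries.}\tag{3.1}$$
For binary input, this says that the support of the log-likelihood ratio has a finite accumulation point. Every finite constellation in additive Gaussian noise satisfies (3.1).

Let $\mathcal C_{P,M}$ be the ensemble of $M$ independent codewords with law $P$. When $P$ is uniform on a type class, this is the fixed type ensemble of [1].

**Theorem 2.** *Let a DIMC satisfy (3.1), and let $\delta,R_0>0$. There is $c>0$ such that the following hold for all large $n$, all $M\ge e^{nR_0}$ and all permutation invariant $P$.*

1) *Under ML decoding, $P_e(\mathcal C_{P,M})\le\epsilon_{\rm mc}(P,Me^{\gamma+\delta})+e^{-cn}$.*

2) *Every code of size $M$ whose codeword types have the same distribution as under $P$ satisfies $P_e\ge\epsilon_{\rm mc}(P,Me^{\gamma-\delta})-e^{-cn}$.*

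Minimizing over $P$ gives the following.

**Corollary 2.** *Under the same assumptions,*
$$\epsilon_{\rm mc}(n,Me^{\gamma-\delta})-e^{-cn}\le P_e^*(n,M)\le\epsilon_{\rm mc}(n,Me^{\gamma+\delta})+e^{-cn}.$$

**Remark 3.** Up to exponentially small changes in error probability, non-signaling assistance is thus worth exactly $\gamma$ nats. In the same sense, the fixed type ensemble is within $o(1)$ nats of the best code of that type.

**Remark 4.** For given $\delta$ and $R_0$, the proof uses only the fact that $g_Y$ falls with positive probability into two particular small balls. The conclusion for that $\delta$ therefore also holds for suitable finite quantizations of the channel.

## IV. Proof of Theorem 1

Below, $K$ and $c$ denote positive constants. By passing to subsequences, we may assume that $\rho$ converges. Steps 1–4 require only $R=E_0'(\rho)+O(n^{-1/2})$, so that they can be reused in Section V.

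*Step 1: Error probabilities as covering probabilities.* Given the values $a_1,\dots,a_n$ of $A$, define for $z\in\{0,1\}^n$
$$D(z)=\sum_ia_iz_i,\qquad \psi^n_\beta=\sum_i\psi_\beta(a_i),\qquad P_\beta(z)=e^{-\beta D(z)-\psi_\beta^n},$$
with $\infty\cdot0=0$. The channel noise has law $P_1$. Put
$$B(s)=\{z:D(z)\le s\},\qquad S=2^n/M,\qquad\lambda(s)=|B(s)|/S.$$
For a function $F$ of $s$ and the $a_i$, let
$$\Pi[F]=\mathbf E\Big[Se^{-\psi_1^n}\int e^{-s}F(s)\,ds\Big].$$
Then $\Pi[\lambda]=1$. By convexity and translation invariance, the uniform $P$ minimizes (1.2). Hence
$$1-\epsilon_{\rm mc}(n,Me^\alpha)=\Pi[\min\{\lambda,e^{-\alpha}\}].\tag{4.1}$$

As in (1.1), we have $1-P_e=\Pi[\mathrm{cov}]$, where $\mathrm{cov}(s)$ is defined as follows.

- For a fixed code, it is the probability that the code meets $B(s)$ after a uniformly random permutation and translation.
- For $M$ independent uniform codewords, it is $1-(1-\lambda/M)^M\ge1-e^{-\lambda}$.
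- For Gallager ensemble, it is the probability that $\mathbf Hz=\mathbf s$ for some $z\in B(s)$, where $\mathbf s$ is an independent uniform syndrome.

*Step 2: Change of measure.* Define $s_*$ and $b_n$ by
$$e^{\beta s_*+\psi_\beta^n}=S\beta\sqrt{2\pi nV_\rho},\qquad b_n=e^{-n(E_0(\rho)-\rho R)}(2\pi n\beta^2V_\rho)^{-(1+\rho)/2}.$$
Then $Se^{-\psi_1^n-s_*}$ equals $b_n$ times the density of the tilted law of $(a_1,\dots,a_n)$ with respect to the original law. Therefore
$$\Pi[F]=b_n\,\mathbf E_\rho\int e^{-u}F(s_*+u)\,du.\tag{4.2}$$
From here on, probabilities concerning the $a_i$ refer to the tilted law.

*Step 3: The size of $B(s)$.* Put $\theta(u)=e^{-\beta u}\lambda(s_*+u)$. Let $Z^n\sim P_\beta$, and let $\mathcal E$ be an independent unit exponential variable. Then $\theta(u)/\sqrt{2\pi nV_\rho}$ is the density of $D(Z^n)+\mathcal E/\beta$ at $s_*+u$. In particular, $\sup_u\theta(u)\le K\sqrt n$.

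The summands of $D(Z^n)$ have bounded third moments, and its variance is $\sum_iv_\beta(a_i)$. By Hoeffding's inequality, this variance is at least $nV_\rho/2$ outside an event of probability $e^{-cn}$. The Berry–Esseen theorem then bounds the $P_\beta$-probability that $D$ lies in any given unit interval by $K/\sqrt n$. Thus
$$\sup_u\theta(u)\le K\quad\text{with probability at least }1-e^{-cn}.\tag{4.3}$$

Let $w$ be the difference between $s_*$ and the mean of $D(Z^n)$, divided by $\sqrt{nV_\rho}$. By the definition of $s_*$,
$$w=\frac{\ln S-\sum_ih_\beta(a_i)}{\beta\sqrt{nV_\rho}}+o(1).\tag{4.4}$$
We claim that, for each fixed $u$,
$$\theta(u)-e^{-w^2/2}\to0\quad\text{in probability.}\tag{4.5}$$

To prove this, apply Proposition 1 of Appendix B to a randomly permuted and translated code. Take the score $-D$, the threshold $-s$, and $\kappa=1/2$. Take for $\mathcal G$ the set of vectors $(0,-a)$ with $a$ finite and in the support of $A$. This set satisfies (3.1) by (2.1).

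With probability tending to one, the index sets $I,I'$ of that proposition have at least $cn$ elements. Hoeffding's inequality, with $t$ uniform, then gives $P_\beta\{\text{atypical}\}\le e^{-cn}$. Every word of $B(s)$ has $P_\beta$-probability at least $e^{-\beta s-\psi_\beta^n}$. So the atypical part of $\lambda(s_*+u)$ is $O(\sqrt n\,e^{-cn})$.

Since $\delta$ in (B.1) is arbitrary, it follows that for each fixed $L$,
$$\sup_{0\le u'\le L}|\theta(u-u')-\theta(u)|\to0\quad\text{in probability.}$$
On the other hand, the Berry–Esseen theorem for $D(Z^n)+\mathcal E/\beta$ gives, with probability tending to one,
$$\Big|\int_0^L\theta(u-u')\,du'-Le^{-w^2/2}\Big|\le K,$$
where $K$ does not depend on $L$. Dividing by $L$ and letting $L\to\infty$ proves (4.5).

*Step 4: The covering probabilities.* Fix $u$ and put $s=s_*+u$. For any sequence of codes, (B.2) and the estimate of the atypical part in Step 3 give
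$$(\mathrm{cov}-1+e^{-\lambda})^+\to0\quad\text{in probability.}$$
This quantity is also at most $\min\{1,\lambda^2\}$, because $\mathrm{cov}\le\min\{1,\lambda\}$.

For Gallager ensemble, let $N$ count the $z\in B(s)$ with $\mathbf Hz=\mathbf s$. Any $j$ affinely independent words are all counted with probability $S^{-j}$. The cases $j=1,2$ give $\lambda-\lambda^2/2\le\mathrm{cov}\le\lambda$. Hence $|\mathrm{cov}-1+e^{-\lambda}|\le\min\{1,\lambda^2\}$.

To handle affine dependence, fix a word $x$ and put $\omega_i=e^{-2\beta a_i/3}$. The number of pairs $(z,z')$ with $z$, $z'$ and $z\oplus z'\oplus x$ all in $B(s)$ is at most
$$e^{2\beta s}\sum_{z,z'}e^{-\frac{2\beta}3[D(z)+D(z')+D(z\oplus z'\oplus x)]}\le e^{2\beta s}\prod_i(1+3\omega_i^2).$$
Here coordinate $i$ contributes either $1+3\omega_i^2$ or $3\omega_i+\omega_i^3$, and the first is the larger. By the inequality of arithmetic and geometric means,
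$$1+3\omega_i^2\le(1+\omega_i^{3/2})^2=e^{2\psi_\beta(a_i)},$$
with strict inequality when $0<a_i<\infty$. So, with probability tending to one, the number of such pairs is at most $e^{2\beta s+2\psi_\beta^n-cn}=o(S^2)$, uniformly in $x$.

An affinely dependent $j$-tuple of distinct words consists of $i<j$ affinely independent words and some further words. Each further word is a sum of at least three of the independent ones. For fixed $i,j$, there are therefore $|B(s)|^{i-2}o(S^2)$ such tuples, and each is counted with probability $S^{-i}$.

Since $S\to\infty$ and $\lambda$ is bounded by (4.3), the $j$th factorial moment of $N$ is $\lambda^j+o(1)$. The Bonferroni inequalities now give $\mathrm{cov}-1+e^{-\lambda}\to0$ in probability.

We next integrate these estimates in (4.2). Since $2\beta-1$ stays bounded away from zero, (4.3) provides the integrable majorant $Ke^{-u}\min\{1,e^{2\beta u}\}$. The exceptional event in (4.3) contributes $O(ne^{-cn})$. Using independent codewords for the upper bound on $P_e^*$, we obtain for both choices of $P_e$
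$$1-P_e=\Pi[1-e^{-\lambda}]+o(b_n).\tag{4.6}$$

*Step 5: Evaluation.* Now let $R=E_0'(\rho)$. By (2.2) and (4.4), $w$ is asymptotically normal with mean zero and variance $\mathrm{Var}_\rho h_\beta(A)/(\beta^2V_\rho)$. Hence
$$b_n\mathbf E_\rho e^{-w^2/(2\beta)}\sim b_n\sqrt{\beta^3V_\rho/|E_0''(\rho)|}=\ell_n.$$
Let $G$ be continuous and piecewise smooth, with $|G(\lambda)|\le K\min\{1,\lambda^2\}$. Use (4.2), (4.5) and dominated convergence, and substitute $\lambda=e^{\beta u-w^2/2}$. This gives
$$\frac{\Pi[G(\lambda)]}{\ell_n}=(1+\rho)\int_0^\infty G(\lambda)\lambda^{-2-\rho}d\lambda+o(1)=\int_0^\infty G'(\lambda)\lambda^{-1-\rho}d\lambda+o(1).\tag{4.7}$$

Take
$$G_\alpha(\lambda)=\min\{\lambda,e^{-\alpha}\}-1+e^{-\lambda}.\tag{4.8}$$
The last integral in (4.7) is then $(\Gamma(1-\rho)-e^{\rho\alpha})/\rho$. This is immediate for $\rho<0$, and it extends analytically to $\rho<1$. Together with (4.1) and (4.6), it proves (2.3).

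If $\rho>0$ stays away from zero, the same domination allows $G=\lambda-1+e^{-\lambda}$, for which the integral is $\Gamma(1-\rho)/\rho$. If $\rho<0$ stays away from zero, it allows $G=1-e^{-\lambda}$, for which the integral is $\Gamma(-\rho)$. This proves (2.4). ∎

## V. Proof of Corollary 1

Let $\ln M=nC-\sqrt{nV}q+\frac12\ln n+K_n$ with $K_n$ bounded. Apply Steps 1–4 above with $\rho=0$, so that $b_n=(2\pi nV_0)^{-1/2}$.

Put $x=\ln M-\frac12\ln(2\pi nV_0)$, and let $\imath_n$ be the sum of $n$ independent copies of $\imath$. The event $\imath_n\ge x$ is the event that the channel noise satisfies $D\le s_*$. Its probability is $\Pi[\lambda(\min\{s,s_*\})]$. By (4.6),
$$P_e=\Pr\{\imath_n<x\}+\Pi\big[\lambda(\min\{s,s_*\})-1+e^{-\lambda(s)}\big]+o(n^{-1/2}).$$

When the bound in (4.3) holds, the bracket at $s=s_*+u$ is at most $K\min\{1,e^{2u}\}$ in absolute value. By (4.5), it can be replaced by $G_{w^2/2}(e^{u-w^2/2})$. Since $\int_0^\infty G_\alpha(\lambda)\lambda^{-2}d\lambda=\gamma-\alpha$, the middle term equals
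$$b_n\mathbf E\big[e^{-w^2/2}(\gamma-w^2/2)\big]+o(n^{-1/2}).$$
By (4.4), $w$ is asymptotically normal with mean $q\sqrt{V/V_0}$ and variance $V/V_0-1$. Completing the square shows that this term is
$$\frac{\phi(q)}{\sqrt{nV}}\Big(\gamma-\frac12-\frac{V_0}{2V}(q^2-1)+o(1)\Big).$$

The variable $\imath$ is nonlattice by (2.1). It has all moments, since $\imath\le\ln2$ and $\Pr\{\imath<-u\}\le e^{-u}$. Esseen's expansion [19, Sec. XVI.4] therefore gives, uniformly in $z$,
$$\Pr\{\imath_n<nC+z\sqrt{nV}\}=Q(-z)+\frac{T(1-z^2)\phi(z)}{6V^{3/2}\sqrt n}+o(n^{-1/2}).$$
Combining these expressions, we get
$$P_e=\epsilon+\frac{\phi(q)}{\sqrt{nV}}\,\big(K_n-K_\epsilon+o(1)\big)$$
both for the best code and for Gallager ensemble. Since $P_e^*(n,M)$ is nondecreasing in $M$, the corollary follows. ∎

## VI. Proof of Theorem 2

We may assume $\delta<\gamma$. In part 2), permute the coordinates of the code uniformly at random. In both parts, we then have a random family of words with a permutation invariant law and mean counting measure $MP$.

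*Step 1: Atypical words.* Choose $\kappa>0$ so that, for large $n$, at most $e^{nR_0/2}$ words contain a letter with frequency above $1-\kappa$. Discard these words. The integrands that we compare lie in $[0,1]$, and they change only where a discarded word has $p(y^n|x^n)\ge e^s$. So each probability changes by at most $e^{-nR_0/2}$.

For fixed $y^n$, apply Proposition 1 to the remaining words, with $f_i=\ln p(y_i|\cdot)$ and $\beta=1$. Use an integer window $2L$ and a tolerance $\delta_1\le0.03$, both chosen below. Put
$$\nu=\frac1M\int e^s\lambda^{\rm at}(s)\,ds=\sum_{x^n\text{ atypical}}P(x^n)p(y^n|x^n).$$

The probabilities $\Pr\{\|g_Y-g\|\le r\mid X=x\}$ are positive. They are proportional to $e^{g(x)}$ within factors $e^{\pm r}$, and the same holds for $g'$. Apply Hoeffding's inequality given the transmitted word, with $t$ equal to its type. It shows that this word is typical except with exponentially small probability. Thus
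$$\int\nu\,dy^n\le e^{-c_1n}.\tag{6.1}$$

*Step 2: An estimate for fixed $y^n$.* Let $s_0=\sup\{s:\lambda(s)\ge1\}$ and $\ell=e^{s_0}/M$, with $\ell=0$ if this set is empty. With $G_\alpha$ as in (4.8), we claim that $L$, $\delta_1$ and a constant $K_1$ can be chosen so that, for $\alpha=\gamma\pm\delta$,
$$\frac1M\int e^s(\mathrm{cov}-1+e^{-\lambda})^+ds\le\frac\delta2\ell+K_1\nu,\tag{6.2}$$
$$\Big|\frac1M\int e^sG_\alpha(\lambda)\,ds-(\gamma-\alpha)\ell\Big|\le\frac\delta2\ell+K_1\nu.\tag{6.3}$$
Both integrands are bounded in absolute value by $Ke^s\min\{1,\lambda^2\}$, where $K$ is an absolute constant.

We first bound the tails. For $s>s_0$, we have $\lambda^{\rm at}\le\lambda<1$. By (B.1), $\lambda(s+1)\le0.4\lambda(s)+2\lambda^{\rm at}(s)$, and so
$$\lambda(s+1)^2\le0.16\lambda(s)^2+5.6\lambda^{\rm at}(s).$$
Therefore $F(s)=M^{-1}\int_s^\infty e^{s'}\lambda(s')^2ds'$ satisfies
$$F(s+1)\le\tfrac12F(s)+16\nu\qquad(s\ge s_0).$$
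If $\ell=0$, this gives $F(-\infty)\le32\nu$, and the claim follows. Otherwise $F(s_0)\le(e-1)\ell+F(s_0+1)$, and hence
$$F(s_0)\le4\ell+32\nu,\qquad F(s_0+L)\le2^{2-L}\ell+64\nu.$$
The range $s<s_0-L$ contributes at most $Ke^{-L}\ell$. Choose $L$ so that the range $|s-s_0|>L$ contributes at most $\delta\ell/8+O(\nu)$. Make $L$ large enough also that the range $|u|>L$ contributes at most $\delta/8$ to
$$\int e^uG_\alpha(e^{-u})\,du=\gamma-\alpha.$$

The integrals in (6.2) and (6.3) are $O(\ell+\nu)$. So if $\nu>\delta_1\ell$, the claim holds with $K_1=O(1/\delta_1)$.

Suppose instead that $\nu\le\delta_1\ell$. For $s\ge s_0-L$ we then have
$$\lambda^{\rm at}(s)\le Me^{-s}\nu\le\delta_1e^L.$$
Apply (B.1) at $s_0-L$, where $\lambda\ge1$. For $0\le u\le2L$, it gives
$$\lambda(s_0-L+u)=\lambda(s_0-L)\big(e^{-u}+O(\delta_1e^L)\big).$$
Since $\lambda$ crosses $1$ at $s_0$, it follows that $\lambda(s_0+u)\to e^{-u}$ uniformly on $|u|\le L$ as $\delta_1\to0$. By (B.2), the factor $(\mathrm{cov}-1+e^{-\lambda})^+$ tends uniformly to zero on the same range. Taking $\delta_1$ small proves the claim.

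*Step 3: Conclusion.* Replacing $M$ by $Me^\alpha$ in (1.2) amounts to replacing $\min\{1,\lambda\}$ by $\min\{\lambda,e^{-\alpha}\}$.

For $\alpha=\gamma+\delta$, (6.3) gives $M^{-1}\int e^sG_\alpha(\lambda)\,ds\le K_1\nu$. Independent codewords have $\mathrm{cov}\ge1-e^{-\lambda}$. Integrating over $y^n$ and using (6.1) proves part 1).

For $\alpha=\gamma-\delta$, (6.2) and (6.3) together give
$$\frac1M\int e^s\big(\mathrm{cov}-\min\{\lambda,e^{-\alpha}\}\big)ds\le2K_1\nu.$$
Integrating over $y^n$ proves part 2). ∎

## VII. Comparison with Existing Bounds

### A. Achievability

The bounds of [1] use a threshold decoder and are tight to the second order. Theorems 1 and 2 treat the same ensembles under ML decoding and are tight through the constant term. Unlike the bounds of [1], they are asymptotic.

Honda [10] found the exact asymptotics of the error probability of independent codewords below capacity. The value in (2.4) for $\rho>0$ is thus known for that ensemble. For random linear codes, Domb, Zamir and Feder [12] showed that the random coding exponent is exact. What Theorem 1 adds is that Gallager ensemble attains the same prefactor, and that no code improves on it.

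### B. Converse

For finite output alphabets, Moulin [5] bounded the constant term of $\ln M^*(n,\epsilon)$ within one nat on weakly symmetric nonlattice channels, and typically within a few nats otherwise. Yavas, Kostina and Effros [11] gave related bounds in the moderate deviations regime. Altuğ and Wagner [6] found the order of the prefactor for symmetric channels with finite alphabets.

Elkayam and Feder [9] bounded the gap between random coding and the meta-converse by $-\ln(1-\varsigma)/\varsigma$. Their bound assumes a log-concave error spectrum with log-slope $\varsigma$, and it tends to one nat as $\varsigma\to0$. The factor $1-1/e$ between unassisted and non-signaling success probabilities is due to Barman and Fawzi [13].

The converse bounds in these works do not exceed the minimax meta-converse. Theorems 1 and 2 show that it is not tight under (2.1) or (3.1), and they identify the exact gap.

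### C. Covering inequalities

Lemma 1 below is a one-sided, asymptotic analogue of Šidák's inequality [14]. Hoehner and Kur [15] used the two-sided inequality to show that random partial coverings of a high-dimensional sphere are optimal among antipodal ones, for a restricted number of caps. Mulgund [16] proved a sharp comparison with the regular simplex for Gaussian maxima, which gives the asymptotic content of Lemma 1 when all thresholds are equal. We need unequal thresholds and give a direct proof.

The use of random exchanges was suggested by the theory of competing particle systems [17]. There, invariance under random perturbations forces Poisson statistics on the leading particles.

## VIII. Conclusion

Under (2.1), Gallager parity check ensemble is optimal to within $o(1)$ nats at fixed error probability and at all rates strictly between the critical rate and capacity. Under (3.1), Shannon random code ensemble is optimal to the same accuracy, up to an exponentially small change in error probability.

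The statement one would most like is the corresponding one for every nonsingular channel, including the binary symmetric channel. We have not proved it. With finitely many outputs, an exchange of coordinates cannot change a log-likelihood by an arbitrarily small nonzero amount, and Remark 4 is all that our argument gives. Rates at or below the critical rate are also left open.

## Appendix A. Unions of Rare Half-Spaces

Put $\Phi=1-Q$ and
$$\eta(\tau)=\sup_{\theta\ge\tau}\Big\{\frac{\theta\,\phi(\theta/2)}{\Phi(\theta/2)}-\ln\Phi(\theta/2)\Big\}.$$
Note that $\eta(\tau)\to0$ as $\tau\to\infty$.

**Lemma 1.** *Let $W_1,\dots,W_N$ be jointly Gaussian with zero means, unit variances and arbitrary correlations. Let $\theta_j\ge\tau>0$ and $\lambda=\sum_jQ(\theta_j)$. If $e^{\eta(\tau)}\lambda<3\tau^2/8$, then*
$$\Pr\{W_j\le\theta_j\text{ for all }j\}\ge\exp(-e^{\eta(\tau)}\lambda).$$

*Proof.* By continuity, assume that the covariance matrix $\Sigma$ is nonsingular. Write $\eta=\eta(\tau)$, and let $F$ be the probability in the lemma, viewed as a function of the thresholds. Put
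$$H_j(u)=\Pr\{W_k\le\theta_k\text{ for all }k\ne j\mid W_j=u\}.$$
Then $\partial_jF=\phi(\theta_j)H_j(\theta_j)$. Each $H_j$ is positive. It is log-concave by Prékopa's theorem [18] that marginals of log-concave functions are log-concave.

Let $m_j$ be the mean of $W_j$ given the event in the lemma. Gaussian integration by parts gives $Fm_j=-\sum_k\Sigma_{jk}\partial_kF$. Since $\Sigma$ is positive definite,
$$\sum_jm_j\,\partial_jF\le0.\tag{A.1}$$

Suppose for now that $F\ge e^{-3\tau^2/8}$. Fix $j$, and write $\theta=\theta_j$ and $H=H_j$. Choose the real number $\zeta$ for which $\tilde H(u)=H(\theta)e^{-\zeta(\theta-u)}$ satisfies
$$\int_{-\infty}^\theta\tilde H\phi=\int_{-\infty}^\theta H\phi=F.$$
Explicitly,
$$\frac F{H(\theta)}=\int_{-\infty}^\theta e^{-\zeta(\theta-u)}\phi(u)\,du=e^{-\zeta\theta+\zeta^2/2}\,\Phi(\theta-\zeta).\tag{A.2}$$
The integral is strictly decreasing in $\zeta$. At $\zeta=\theta/2$, it is at most $e^{-3\theta^2/8}\le F/H(\theta)$. Hence $\zeta\le\theta/2$.

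The function $\ln(H/\tilde H)$ is concave and vanishes at $\theta$. So on $(-\infty,\theta)$, the difference $H-\tilde H$ changes sign at most once, from negative to positive. Comparing the means of the two densities gives
$$m_j\ge\zeta-\frac{\phi(\theta-\zeta)}{\Phi(\theta-\zeta)}.$$
Put $x_j=H_j(\theta_j)/F$. The ratio $\phi/\Phi$ is decreasing and $\theta-\zeta\ge\theta/2$. So the last inequality and (A.2) yield
$$\ln x_j\le\theta_jm_j+\eta.$$
Using $x-e^\eta\le x(\ln x-\eta)$ and then (A.1), we obtain
$$\sum_j\frac{\phi(\theta_j)}{\theta_j}(x_j-e^\eta)\le\sum_j\phi(\theta_j)x_jm_j\le0.\tag{A.3}$$

Now raise the thresholds along $\theta_j(s)=\sqrt{\theta_j^2+2s}$. Along this path, $F$ increases to $1$. Wherever $F\ge e^{-3\tau^2/8}$, inequality (A.3) reads
$$\frac d{ds}\ln F\le-e^\eta\frac d{ds}\sum_jQ(\theta_j(s)).$$
If $F\ge e^{-3\tau^2/8}$ at $s=0$, integration from $0$ to $\infty$ proves the lemma. Otherwise, integration from the point where $F=e^{-3\tau^2/8}$ gives $3\tau^2/8\le e^\eta\lambda$, contrary to the hypothesis. ∎

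**Lemma 2.** *For each $\delta>0$ there is $\tau$ such that, for every $\tau'>\tau$, some $\varepsilon>0$ has the following property. Let $\varsigma$ be a vector of independent uniform signs. Let $v_1,\dots,v_N$ be Euclidean unit vectors with entries of absolute value at most $\varepsilon$, and let $\theta_j\in[\tau,\tau']$. Put $\lambda=\sum_j\Pr\{\langle v_j,\varsigma\rangle\ge\theta_j\}$. Then*
$$\Pr\{\langle v_j,\varsigma\rangle\ge\theta_j\text{ for some }j\}\le1-e^{-\lambda}+\delta.$$

*Proof.* The inequality is trivial unless $\lambda\le\ln(1/\delta)$. By Lemma 1, choose $\tau$ so that its Gaussian version holds on this range with $\delta/2$.

For small $\varepsilon$, the Berry–Esseen theorem shows that each event has probability at least $Q(\tau')/2$. So $N$ is bounded. If no $\varepsilon$ worked, we could choose counterexamples with $\varepsilon\to0$ along which $N$, the thresholds and the Gram matrices converge. The multivariate Lindeberg theorem would then contradict the Gaussian version, since the limiting marginals have no atoms. ∎

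## Appendix B. Poisson Covering Property

Let $f(x^n)=\sum_if_i(x_i)$ be a score, where $f_i:\mathcal X\to[-\infty,\infty)$. Consider a random family of words of bounded size, with repetitions allowed, whose law is invariant under coordinate permutations. Let $\lambda(s)$ be the expected number of members with score at least $s$. Let $\mathrm{cov}(s)$ be the probability that there is at least one such member.

Given $g,g'\in\mathbb R^{\mathcal X}$ and $r>0$, let $I$ be the set of $i$ for which $f_i$ is finite and $\|f_i-f_i(x_0)-g\|\le r$. Define $I'$ in the same way from $g'$. Given also $\beta$, $\kappa$ and $m_0$, call a word *typical* if both of the following hold.

- The sets $I$ and $I'$ have at least $m_0$ elements each.
- For some distribution $t$ with $\max_xt(x)\le1-\kappa$, the empirical distributions of the word on $I$ and $I'$ are within total variation $\sqrt r$ of the distributions proportional to $te^{\beta g}$ and $te^{\beta g'}$, respectively.

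Let $\lambda^{\rm at}(s)$ be the part of $\lambda(s)$ due to atypical words.

**Proposition 1.** *Let $\mathcal G$ satisfy (3.1). Fix $\delta,\kappa,L>0$ and a compact set $J\subset(0,\infty)$. There are $g,g'\in\mathcal G$ and $m_0$ such that the following holds for every sufficiently small $r$. For all $n$, all scores and families as above, all $\beta\in J$, all real $s$ and all $u\in[0,L]$,*
$$|\lambda(s+u)-e^{-\beta u}\lambda(s)|\le\delta\lambda(s)+2\lambda^{\rm at}(s),\tag{B.1}$$
$$\mathrm{cov}(s)\le1-e^{-\lambda(s)}+\delta+2\lambda^{\rm at}(s).\tag{B.2}$$

*Proof.* We choose parameters in this order:

1. small $\delta'$ and $\xi$, with $2\xi<\min J$;
2. a large $\sigma_0$;
3. $g=g^{(j)}$ and $g'=g^{(0)}$, with $\Delta=\|g-g'\|$ small;
4. an integer $m$, then a large $m_0$, then a small $r<\Delta/2$.

The sets $I$ and $I'$ are then disjoint. If either has fewer than $m_0$ elements, then $\lambda^{\rm at}=\lambda$ and there is nothing to prove.

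*Step 1: Random exchanges.* Independently of the family, draw $i_1,\dots,i_m$ from $I$ and $i'_1,\dots,i'_m$ from $I'$, uniformly without replacement. For a word of finite score, let $2v_k$ be the decrease in score when its letters at $i_k$ and $i'_k$ are exchanged. Then $|v_k|\le2\Delta$. Put
$$U=\sum_kv_k,\qquad\sigma^2=\sum_kv_k^2.$$
The exchanges generate a group of order $2^m$. On an orbit, $\bar f=f-U$ and $\sigma$ are constant, and the score runs through $\bar f+\sum_k\pm v_k$.

Call a word *regular* if
$$\sigma_0\le\sigma\le K\sigma_0\quad\text{and}\quad|U-\beta\sigma^2|\le\xi\sigma^2,$$
where $K$ is specified below. We claim that each typical word is regular with probability at least $1-\delta'$.

Consider first an ideal model. The $m$ letter pairs $(x,x')$ are independent, with probabilities proportional to $t(x)t(x')e^{\beta g(x)+\beta g'(x')}$, and
$$v=\tfrac12\big[(g-g')(x)-(g-g')(x')\big].$$
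Exchanging the two letters negates $v$ and multiplies the probability by $e^{-2\beta v}$. Hence
$$\mathbf Ev=\mathbf E[v\tanh\beta v]=\beta\,(1+O(\Delta^2))\,\mathbf Ev^2.$$
By (3.1) and $\max_xt(x)\le1-\kappa$, we have $c_0\Delta^2\le\mathbf Ev^2\le\Delta^2$ for large $j$. Here $c_0>0$ does not depend on $j$, $t$ or $\beta\in J$.

Take $m=\lceil4\sigma_0^2/(c_0\Delta^2)\rceil$ and $K=\sqrt{11/c_0}$. Then
$$4\sigma_0^2\le\mathbf E\sigma^2\le5\sigma_0^2/c_0,\qquad\mathrm{Var}\,U\le\mathbf E\sigma^2,\qquad\mathrm{Var}\,\sigma^2\le\Delta^2\,\mathbf E\sigma^2.$$
For small $\Delta$, Chebyshev's inequality shows that, with probability $1-O((\xi\sigma_0)^{-2})$,
$$\tfrac12\mathbf E\sigma^2\le\sigma^2\le2\mathbf E\sigma^2\quad\text{and}\quad|U-\beta\sigma^2|\le\tfrac12\xi\sigma^2.$$

The letters actually drawn from a typical word are within total variation $O(m\sqrt r+m^2/m_0)$ of this model. Each $v_k$ is within $2r$ of its ideal value. This proves the claim.

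Let $\lambda^{\rm ir}(s)$ be the part of $\lambda(s)$ due to irregular words. Averaging over the indices, we get
$$\mathbf E\lambda^{\rm ir}(s)\le\lambda^{\rm at}(s)+\delta'\lambda(s).\tag{B.3}$$

*Step 2: Balanced orbits.* Fix the indices and $s$. On an orbit with $\sigma_0\le\sigma\le K\sigma_0$, the variable $U/\sigma$ is a normalized sum of independent signs. Its distribution function is within $O(\Delta)$ of the normal one, by the Berry–Esseen theorem. Since $\Delta$ is chosen after $\sigma_0$, its tail probabilities at levels $O(\sigma_0)$ are Gaussian up to an arbitrarily small relative error. We also use
$$\theta\le-\frac{d}{d\theta}\ln Q(\theta)\le\theta+\frac1\theta\qquad(\theta>0).\tag{B.4}$$

Put $\theta=(s-\bar f)/\sigma$. Call an orbit *balanced* if
$$\sigma_0\le\sigma\le K\sigma_0\quad\text{and}\quad|\theta-\beta\sigma|\le2\xi\sigma.$$
In an unbalanced orbit, at most half of the words with score at least $s$ are regular. Indeed, none is regular if $\sigma$ is out of range or if $\theta>(\beta+2\xi)\sigma$. If $\theta<(\beta-2\xi)\sigma$, then by (B.4) the regular fraction is at most
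$$\frac{\Pr\{U\ge(\beta-\xi)\sigma^2\}}{\Pr\{U\ge(\beta-2\xi)\sigma^2\}}\le2e^{-\xi(\beta-2\xi)\sigma_0^2}\le\frac12.$$
The mean counting measure of the family is uniform on each orbit. So the unbalanced orbits contribute at most $2\lambda^{\rm ir}(s)$ to $\lambda(s)$.

*Step 3: Proof of (B.1).* On a balanced orbit, raising $s$ by $u$ multiplies the contribution by $Q(\theta+u/\sigma)/Q(\theta)$, up to an arbitrarily small relative error. By (B.4), this factor is within $\delta/2$ of $e^{-\beta u}$ when $\xi$ is small and $\sigma_0$ is large. The unbalanced orbits contribute at most $2\lambda^{\rm ir}(s)$ to the left side of (B.1). Averaging over the indices and using (B.3) with $\delta'\le\delta/4$ proves (B.1).

*Step 4: Proof of (B.2).* Apply an independent uniform element of the exchange group to the whole family. This does not change its law.

Condition on the original family. For a member in a balanced orbit, the event that its new score is at least $s$ has the form in Lemma 2. The thresholds lie between $(\min J-2\xi)\sigma_0$ and $(\max J+2\xi)K\sigma_0$, and the entries are at most $2\Delta/\sigma_0$ in absolute value. For our choice of parameters, the union of these events therefore has probability at most $1-e^{-\Lambda}+\delta/2$, where $\Lambda$ is the sum of their conditional probabilities.

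We have $\mathbf E\Lambda\le\lambda(s)$. Apply Jensen's inequality to this bound, and the union bound to the members in unbalanced orbits. With (B.3), this gives
$$\mathrm{cov}(s)\le1-e^{-\lambda(s)}+\frac\delta2+2\delta'\lambda(s)+2\lambda^{\rm at}(s).$$
If $\lambda(s)\le\ln(1/\delta)$, this implies (B.2) for small $\delta'$. If $\lambda(s)>\ln(1/\delta)$, then (B.2) is trivial. ∎

## References

[1] E.-H. Yang and J. Meng, "New non-asymptotic random channel coding theorems," arXiv:1303.0572, 2013.

[2] Y. Polyanskiy, H. V. Poor, and S. Verdú, "Channel coding rate in the finite blocklength regime," *IEEE Trans. Inf. Theory*, vol. 56, 2010.

[3] Y. Polyanskiy, *Channel Coding: Non-asymptotic Fundamental Limits*, Ph.D. thesis, Princeton University, 2010.

[4] M. Tomamichel and V. Y. F. Tan, "A tight upper bound for the third-order asymptotics for most discrete memoryless channels," *IEEE Trans. Inf. Theory*, vol. 59, 2013.

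[5] P. Moulin, "The log-volume of optimal codes for memoryless channels, asymptotically within a few nats," arXiv:1311.0181.

[6] Y. Altuğ and A. B. Wagner, "On exact asymptotics of the error probability in channel coding: symmetric channels," arXiv:1908.11419.

[7] Y. Polyanskiy, "Saddle point in the minimax converse for channel coding," *IEEE Trans. Inf. Theory*, vol. 59, 2013.

[8] W. Matthews, "A linear program for the finite block length converse of Polyanskiy–Poor–Verdú via nonsignaling codes," *IEEE Trans. Inf. Theory*, vol. 58, 2012.

[9] N. Elkayam and M. Feder, "A pairwise-error-probability framework for one-shot information theory," arXiv:2608.06577, 2026.

[10] J. Honda, "Exact asymptotics for the random coding error probability," arXiv:1506.03355; see also arXiv:1707.04401.

[11] R. C. Yavas, V. Kostina, and M. Effros, "Third-order analysis of channel coding in the small-to-moderate deviations regime," arXiv:2203.01418.

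[12] Y. Domb, R. Zamir, and M. Feder, "The random coding bound is tight for the average linear code or lattice," arXiv:1307.5524.

[13] S. Barman and O. Fawzi, "Algorithmic aspects of optimal channel coding," *IEEE Trans. Inf. Theory*, vol. 64, 2018.

[14] Z. Šidák, "Rectangular confidence regions for the means of multivariate normal distributions," *J. Amer. Statist. Assoc.*, vol. 62, 1967.

[15] S. Hoehner and G. Kur, "On the optimality of random partial sphere coverings in high dimensions," arXiv:2501.10607.

[16] A. Mulgund, "Stochastic domination of Gaussian maxima by the regular simplex," arXiv:2609.28452, 2026; see also arXiv:2607.14087.

[17] A. Ruzmaikina and M. Aizenman, "Characterization of invariant measures at the leading edge for competing particle systems," *Ann. Probab.*, vol. 33, 2005.

[18] A. Prékopa, "On logarithmic concave measures and functions," *Acta Sci. Math. (Szeged)*, vol. 34, 1973.

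[19] W. Feller, *An Introduction to Probability Theory and Its Applications*, vol. II, 2nd ed., Wiley, 1971.
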